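# Replica symmetry in the inference of epidemics and other local dynamics on random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stochastic process runs on a sparse random graph, and a statistician who knows the graph and the law of the process sees a partial record of it. We prove that the entropy per vertex of this record converges to the minimum of the Bethe functional over the fixed points of density evolution. This establishes the replica symmetric formula for epidemic inference at all parameter values, including those at which replica symmetry breaking has been reported. The formula holds for every local dynamics with finitely many states and steps, with hard constraints allowed and no convexity assumption. When a vanishing fraction of the vertices is revealed, all multioverlaps concentrate at values given by an optimal fixed point, which also determines the optimal estimation errors. The main step is to generate a slightly perturbed fixed point from finitely valued local functions of the true trajectory. This also yields an exact formula for the entropy of any finitely valued factor of i.i.d. on a random graph.

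## 1. Introduction

Reconstructing the past of a spreading process is one of the basic inverse problems on networks. From a snapshot or a few tests, one would like to know who started an epidemic or a rumour [22], or when each individual was infected. If the laws of the process and of the tests are known, the best answers are read from the posterior distribution. This distribution is a disordered spin system whose spins are whole trajectories. Altarelli et al. [3] wrote down its belief propagation (BP) equations, which opened the problem to the cavity method.

On sparse random networks the resulting predictions are in dispute. Ghio, Aragon, Biazzo and Zdeborová [15] conjectured that BP is optimal in large regions of the phase diagram, and attributed its failures elsewhere to finite-size effects. Braunstein, Budzynski and Mariani [9] derived replica symmetric predictions for the limits of inference, and found hints that they break down in one region. With Ricci-Tersenghi [10], they then exhibited a numerical instability of the replica symmetric solution for the susceptible–infected model, and interpreted it as replica symmetry breaking under the Nishimori conditions. As they point out, the usual argument against this possibility assumes that the overlap with the truth is self-averaging, and there was no such guarantee for epidemics.

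The rigorous theory of sparse inference has mostly concerned signals with independent coordinates. For random factor graphs, the replica symmetric formula was proved by Coja-Oghlan, Krzakala, Perkins and Zdeborová [12] and extended to prescribed degrees in [11]. Both works need a convexity hypothesis for their interpolation bound. The two-community block model, where convexity can fail, has been approached through uniqueness of the BP fixed point [23] and through a representation of subsequential limits as critical values [14]. Montanari [21] showed that a little side information decorrelates the posterior. Barbier and Panchenko [5] proved, for product priors and on average over a perturbation, that all multioverlaps concentrate; we use their term *strong replica symmetry* for this property. An epidemic differs from these models in several ways. Its prior depends on the graph, its weights have hard zeros, and no convexity is available.

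Here we prove the replica symmetric formula for all local dynamics with finitely many states and steps, without any perturbation. We then identify the limit of every multioverlap under vanishing side information. Whatever the instability of [10] signals, it is therefore not a static transition at which the replica symmetric formula fails. We do not decide which fixed point is optimal for a particular epidemic, and we do not study the convergence of BP on finite instances.

The lower bound on the entropy adapts the Aizenman–Sims–Starr scheme [1] and the pinning technique [21], in the form developed for sparse graphs in [11, 12, 13]. The new part is the upper bound, which uses no interpolation between graphs. We show that any fixed point, after an arbitrarily small perturbation, is *endogenous* in the sense of Aldous and Bandyopadhyay [2]: its messages are functions of the true trajectory. We then show that these messages can be recovered exactly from finitely valued labels. Adding the labels to the data can only increase the entropy. The counting bound of Bowen [8] and Backhausz and Szegedy [4], applied to the enlarged data, gives the Bethe functional.

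## 2. Setting and main results

### 2.1. Local dynamics on a random graph: base model

Fix a distribution $D$ on $\{0,1,2,\dots\}$ with mean $c\in(0,\infty)$. For each $N$ take degrees $d_1,\dots,d_N$ with even sum, whose empirical law and mean converge to $D$ and $c$. Vertex $v$ has a set $\partial v$ of half-edges, numbered from $1$ to $d_v$. The graph $G=G_N$ is a uniform perfect matching of the half-edges. The partner of a half-edge $e$ is denoted $e'$.

The vertices hold i.i.d. uniform variables $\omega_v\in[0,1]$. A *finite dynamics* runs for $\tau$ steps. At each step, $v$ sends a symbol from a fixed finite alphabet along each of its half-edges. These symbols are a given function of $d_v$, $\omega_v$ and the symbols that $v$ received earlier. At the end, $v$ computes from $d_v$, $\omega_v$ and all the symbols it received a hidden value $X_v\in\mathcal X$ and an observation $Y_v\in\mathcal Y_{d_v}$. The set $\mathcal X$ is finite, and $\ln|\mathcal Y_d|\le C(d+1)$. The statistician knows the rules, $G$ and $Y=(Y_v)$.

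The *transcript* $\xi_e$ is the pair formed by the word sent and the word received along $e$. We write $\bar a$ for the pair $a$ with its two words exchanged. The *state* of $v$ is $\sigma_v=(\xi_{\partial v},X_v)$.

Let $\psi_d(\mathbf a,x,y)$ be the probability that a vertex of degree $d$, fed with the second words of $\mathbf a=(a_1,\dots,a_d)$, sends their first words and outputs $(x,y)$. By induction on time, a consistent family of transcripts is the true one exactly when every vertex reproduces it in this sense. This gives the product formula behind the dynamic cavity method [3, 18]:

$$
\mathbb P(\sigma,Y\mid G)=\prod_v\psi_{d_v}(\sigma_v,Y_v)\prod_{\{e,e'\}}\mathbf 1(\xi_{e'}=\bar\xi_e).\tag{2.1}
$$

The normalisation of the posterior is the evidence $\mathbb P(Y\mid G)$. The free energy of the model is thus the Shannon entropy $H(Y\mid G)$.

### 2.2. Examples

In the susceptible–infected (SI) model, each vertex is initially infected with probability $\gamma$. At each step an infected vertex transmits along each half-edge with probability $\lambda$. The symbols say whether a transmission occurs, and $X_v\in\{0,\dots,\tau,\infty\}$ is the infection time. A snapshot is the observation $Y_v=\mathbf 1(X_v\le\tau)$. With $D=\delta_3$, $\lambda=1$ and $\tau=8$ this is the model of [10], where the instability is reported for $\gamma\in[0.00542,0.0152]$.

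Recoveries, reinfections, non-Markovian transmission and noisy tests fit the same description. So do *sensors*, which report $X_v$ at a random set of vertices [15]. Other examples are voter, majority and parallel Glauber dynamics started from independent states, and randomised local algorithms.

### 2.3. Finite dynamics: Bethe functional, perturbed model and multioverlap concentration

**The tree.** Let $\mathbb T$ be the Galton–Watson tree whose root $o$ has degree law $D$ and whose other vertices have degree law $dD(d)/c$. Its half-edges are numbered uniformly at random at each vertex. We use the standard fact that $G_N$ converges locally in probability to $\mathbb T$ [16]. That is, the average over the vertices of a bounded function of a fixed-radius neighbourhood, including its i.i.d. variables, converges in probability to its mean on $\mathbb T$.

The *branch behind* $e$ is the subtree on the side of $e'$. Averages over half-edges converge to means on the *edge-rooted tree*, which consists of two independent branches joined by an edge.

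Let $\kappa(a)$ be the probability that a random branch, fed with the first word of $a$, returns the second. As in (2.1), the law of $(\sigma_o,Y_o)$ given $d_o=d$, and the law of the transcript in the edge-rooted tree, are

$$
P_d(\mathbf a,x,y)=\psi_d(\mathbf a,x,y)\prod_{i\le d}\kappa(a_i),\qquad p(a)=\kappa(a)\kappa(\bar a).\tag{2.2}
$$

Conditioning the edge-rooted tree on the degree at one end, and on the number of the half-edge there, gives

$$
\sum_d\frac{D(d)}c\sum_{i\le d}P_d(\xi_i=a)=p(a).\tag{2.3}
$$

Let $A$ be the support of $p$. The product formula also gives a *Markov property*: given $\xi_e$, the branch behind $e$, with its states and observations, is independent of the other side, and its law depends only on $\xi_e$.

**Channels and the Nishimori identity.** A *channel* is a Markov kernel with input in $A$. We identify it with the law $\pi$ of the posterior $m\in\Pr(A)$ of an input drawn from $p$, and we may take $m$ itself as the output. By Bayes' rule, which is the Nishimori identity in this setting, the output given the input $a$ then has law

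$$
\pi_a(dm)=\frac{m(a)}{p(a)}\,\pi(dm).
$$

The channels form the weakly compact set $\mathcal C$ of probability measures on $\Pr(A)$ with mean $p$.

Write $\pi'\preceq\pi$ if the output of $\pi'$ can be simulated from that of $\pi$. By Blackwell's theorem [6], this holds if and only if $\int\phi\,d\pi'\le\int\phi\,d\pi$ for all continuous convex $\phi$. In particular the order is closed, and monotone sequences converge. Under such a simulation the posterior $m'$ is a conditional expectation of the posterior $m$, so

$$
\mathbb E|m-m'|^2=\chi(\pi)-\chi(\pi'),\qquad \chi(\pi):=\int|m|^2\,\pi(dm).\tag{2.4}
$$

**Density evolution and the Bethe functional.** In the *star experiment* for $\pi$, one draws $d\sim D$ and $(\sigma,Y)\sim P_d$. The transcripts $\xi_1,\dots,\xi_d$ are then sent through independent copies of $\pi$, with outputs $Z_1,\dots,Z_d$. Given $d$, the density of $(Y,Z_1,\dots,Z_d)$ with respect to counting measure times $\pi^{\otimes d}$ is

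$$
z_d(y;m_1,\dots,m_d)=\sum_{\mathbf a,x}P_d(\mathbf a,x,y)\prod_{i\le d}\frac{m_i(a_i)}{p(a_i)}.
$$

Let $\mathcal L(\pi)$ be the law of the posterior of $X$ given $(d,Y,Z_1,\dots,Z_d)$. Define the residual entropy

$$
\eta(\pi)=H(\sigma\mid d,Y,Z_1,\dots,Z_d).
$$

Now choose instead a pair $(d,i)$, with $i\le d$, with probability $D(d)/c$. *Density evolution* maps $\pi$ to the channel $\mathsf T\pi$ from $\bar\xi_i$ to $(d,i,Y,(Z_j)_{j\ne i})$. Its input has law $p$ by (2.3). The posterior of this input is the BP update $\mathrm{BP}_{d,i}(y;\mathbf m)$, whose $a$-th coordinate is proportional to $z_d(y;\mathbf m)$ evaluated at $m_i=p(a)\delta_{\bar a}$. Thus

$$
\int\phi\,d\mathsf T\pi=\sum_d\frac{D(d)}c\sum_{i\le d}\sum_y\int z_d(y;\mathbf m)\big|_{m_i=p}\,\phi\big(\mathrm{BP}_{d,i}(y;\mathbf m)\big)\prod_{j\ne i}\pi(dm_j).\tag{2.5}
$$

With $\Lambda(x)=x\ln x$, the *Bethe functional* is

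$$
\mathcal B(\pi)=\mathcal V(\pi)+\frac c2\,\mathcal E(\pi,\pi),
$$

where

$$
\begin{aligned}
\mathcal V(\pi)&=-\sum_dD(d)\sum_y\int\Lambda\big(z_d(y;\mathbf m)\big)\,\pi^{\otimes d}(d\mathbf m),\\
\mathcal E(\pi,\nu)&=\iint\Lambda\Big(\sum_{a\in A}\frac{m(a)m'(\bar a)}{p(a)}\Big)\,\pi(dm)\,\nu(dm').
\end{aligned}\tag{2.6}
$$

The coefficient of $D(d)$ in $\mathcal V$ is $O(d+1)$, uniformly on $\mathcal C$. Let $I(\pi)$ be the mutual information between the input and the output of $\pi$. Taking logarithms in Bayes' rule for $\sigma$ and using (2.3) gives

$$
\mathcal V(\pi)=H(\sigma,Y\mid d)-c\,I(\pi)-\eta(\pi).\tag{2.7}
$$

The maps $\mathsf T,\mathcal L,\mathcal B,\eta$ are continuous. For $\mathsf T$ and $\mathcal L$, note that a posterior is undefined only where the density multiplying it vanishes. The map $\mathsf T$ preserves $\preceq$. Its fixed points form a compact set, which contains the limit $\pi^{\rm BP}=\lim_k\mathsf T^k\delta_p$ reached from uninformative messages.

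**Perturbed model.** For $s\in[0,1]$, *pin* each vertex independently with probability $s$, and call $S$ the pinned set. Let $Y^s_v=(Y_v,\sigma_v)$ for $v\in S$, and $Y_v^s=(Y_v,*)$ otherwise.

Let $\mathsf P_s\pi$ be the channel that reveals its input with probability $s$ and otherwise acts as $\pi$. The perturbed model is again a finite dynamics. Its density evolution is $\mathsf T_s=\mathsf P_s\mathsf T$. By (2.7), its Bethe functional is

$$
h_2(s)+\mathcal B_s,\qquad \mathcal B_s:=\mathcal B+s\,\eta,\tag{2.8}
$$

where $h_2$ is the binary entropy function, which accounts for the entropy of $S$.

**Main results for finite dynamics.**

**Theorem 2.1** (Replica symmetric formula). *For every finite dynamics,*

$$
\lim_{N\to\infty}\frac1NH(Y\mid G_N)=h:=\min\{\mathcal B(\pi):\ \pi\in\mathcal C,\ \mathsf T\pi=\pi\}.
$$

*The entropy of $Y$ on the realised graph, divided by $N$, also converges to $h$ in probability.*

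If each $Y_v$ is obtained from $X_v$ through a memoryless channel, it follows that $I(X;Y\mid G_N)/N\to h-H(Y_o\mid X_o)$.

Among the fixed points with $\mathcal B(\pi)=h$, let $\pi^*$ be one that minimises $\eta$. Write $\langle\cdot\rangle_s$ for the average over independent samples $X^1,X^2,\dots$ from the posterior given $(G_N,Y^s)$. Write $\mu^s_v$ and $\mu^s_{vw}$ for its marginals at one and two vertices. For functions $f_1,\dots,f_k:\mathcal X\to[-1,1]$, the associated *multioverlap* is

$$
R=\frac1N\sum_v\prod_{j\le k}f_j(X_v^j).
$$

**Theorem 2.2** (Strong replica symmetry). *For every finite dynamics, every continuous function $\phi$ on $\Pr(\mathcal X)$ and every multioverlap $R$, the three quantities*

$$
\mathbb E\Big|\frac1N\sum_v\phi(\mu_v^s)-\int\phi\,d\mathcal L(\pi^*)\Big|,\qquad 
\frac1{N^2}\sum_{v,w}\mathbb E\|\mu^s_{vw}-\mu^s_v\otimes\mu^s_w\|_{\rm TV},
$$

$$
\mathbb E\Big\langle\Big(R-\int\prod_{j\le k}\mu(f_j)\,\mathcal L(\pi^*)(d\mu)\Big)^2\Big\rangle_s
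$$

*vanish under $\lim_{s\downarrow0}\limsup_{N\to\infty}$.*

No parameter values are excluded, so first-order transitions are covered. In particular, $\mathcal L(\pi^*)$ does not depend on the choice of $\pi^*$. By Bayes' rule, one replica in $R$ may be replaced by the true $X$.

If $\sum_vd_v^2=O(N)$, then $G_N$ is simple with probability bounded away from zero [17]. Both theorems therefore hold for random regular graphs and, by conditioning on the degrees, for Erdős–Rényi graphs of fixed mean degree.

For a bounded loss $\ell$, let $\mathcal R_N(s)$ be the least value of $N^{-1}\sum_v\mathbb E\,\ell(X_v,\hat X_v)$ over all estimators based on $(G_N,Y^s)$. Put

$$
\mathcal R(\pi)=\int\inf_{\hat x}\sum_x\mu(x)\,\ell(x,\hat x)\ \mathcal L(\pi)(d\mu).
$$

**Corollary 2.3** (Optimal errors). *We have $\lim_{s\downarrow0}\limsup_N|\mathcal R_N(s)-\mathcal R(\pi^*)|=0$, and*

$$
\mathcal R(\pi^*)\le\liminf_N\mathcal R_N(0)\le\limsup_N\mathcal R_N(0)\le\mathcal R(\pi^{\rm BP}).
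$$

*If $\pi^{\rm BP}$ is the only minimiser in Theorem 2.1, then BP with a large constant number of iterations comes arbitrarily close to the optimal error, without side information.*

For the sensor model of [15], the perturbation can be removed at almost every sensor density.

**Corollary 2.4** (Sensors). *Suppose that the observation also reports $X_v$ at each vertex independently with probability $\alpha$. For all but countably many $\alpha\in(0,1)$, the three quantities of Theorem 2.2 tend to zero at $s=0$, and $\mathcal R_N(0)\to\mathcal R(\pi^*)$.*

### 2.4. General factors of i.i.d.: the star–edge formula

A *factor* labels each vertex, or each half-edge, by one measurable function of $(\mathbb T,\omega)$ as seen from there. It is *local* if this function depends only on a ball of fixed radius. A local factor can be evaluated on $G_N$, with an arbitrary fixed value where the ball contains a cycle.

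Let $Y$ be a factor on the vertices, and let $W$ be a factor on the half-edges with values in a finite set. We allow $W$ to use additional i.i.d. variables. Define

$$
\mathcal F(Y,W)=H\big(Y_o,(W_e,W_{e'})_{e\in\partial o}\mid d_o\big)-\frac c2\,H(W_e,W_{e'}),\tag{2.9}
$$

where the last entropy is taken in the edge-rooted tree. On regular trees, $\mathcal F\ge0$ is a form of the star–edge inequality [4, 8].

We say that labellings $Y^N$ of $G_N$ *model* $Y$ if, for every $\varepsilon>0$, there is a local factor $Y'$ with

$$
\mathbb P(Y'_o\ne Y_o)\le\varepsilon,\qquad\limsup_N\frac1N\sum_v\mathbb P(Y'_v\ne Y^N_v)\le\varepsilon .
$$

**Theorem 2.5** (Entropy of a factor of i.i.d.). *If $Y$ and $Y^N$ take values in a fixed finite set and $Y^N$ models $Y$, then*

$$
\lim_{N\to\infty}\frac1NH(Y^N\mid G_N)=\inf_W\mathcal F(Y,W).
$$

This covers finitely valued observations of SI and SIR epidemics in continuous time, with arbitrary delays and no time horizon, when the initial infections are independent with density $\gamma>0$. Indeed, order the vertices by their passage time to $v$, breaking ties by path length. Except with probability at most $(1-\gamma)^K$, one of the first $K$ is initially infected. The infection time of $v$ can then be computed in the ball of radius $K$.

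### 2.5. Outline of the paper

Section 3 proves Theorem 2.1. Its first three subsections give the upper bound, and the last two give the lower bound. Section 4 combines the two bounds to show that the data nearly determine the labels built in Section 3.3, and deduces Theorem 2.2. General factors are treated in Section 5 and the corollaries in Section 6. Two technical lemmas are proved in the Appendix.

## 3. The case of finite dynamics: proof of Theorem 2.1

### 3.1. Monotonicity of the Bethe functional

For sparse-graph codes on binary symmetric channels, the following property appears in the work of Kumar, Young, Macris and Pfister [19].

**Lemma 3.1.** *If $\pi$ and $\mathsf T\pi$ are comparable, then $\mathsf T^k\pi$ converges monotonically to a fixed point $\pi_\infty$, and $\mathcal B(\pi_\infty)\le\mathcal B(\pi)$. The same holds for $\mathsf T_s$ and $\mathcal B_s$.*

*Proof.* Send $\xi\sim p$ through $\pi$ and, independently, $\bar\xi$ through $\nu$. By (2.6), the symmetric bilinear form $\mathcal E(\pi,\nu)$ is the mutual information of the two outputs. If $\pi_1\preceq\pi_2$ and $\nu_1\preceq\nu_2$, the four outputs can be realised as a Markov chain $Z_1-Z_2-Z_2'-Z_1'$. The chain rule gives

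$$
\mathcal E(\pi_2-\pi_1,\nu_2-\nu_1)=I(Z_2;Z_2'\mid Z_1)-I(Z_2;Z_1'\mid Z_1)=I(Z_2;Z_2'\mid Z_1,Z_1')\ge0.\tag{3.1}
$$

Let $\nu_u=(1-u)\pi+u\mathsf T\pi$. To differentiate $\mathcal V(\nu_u)$, put an arbitrary channel $\nu$ on half-edge $i$ and $\nu_u$ on the others. The ratio of $z_d$ to its value at $m_i=p$ is the conditional density of $Z_i$ given $(d,i,Y,(Z_j)_{j\ne i})$, with respect to $\nu$. The mean logarithm of the denominator does not depend on $\nu$.

When $(d,i)$ has law $D(d)/c$, the law of $Z_i$ is $\nu$ by (2.3). The mean logarithm of the ratio is therefore $\mathcal E(\nu,\mathsf T\nu_u)$. For each $(d,i)$ it lies between $0$ and $\max_a\ln(1/p(a))$, which justifies differentiating term by term. We obtain

$$
\frac{d}{du}\mathcal B(\nu_u)=-c\,\mathcal E(\mathsf T\pi-\pi,\ \mathsf T\nu_u-\nu_u).
$$

If $\pi\preceq\mathsf T\pi$, then $\pi\preceq\nu_u\preceq\mathsf T\pi\preceq\mathsf T\nu_u$. In the other case all three relations are reversed. In both cases (3.1) shows that the derivative is nonpositive, so $\mathcal B(\mathsf T\pi)\le\mathcal B(\pi)$. Iteration and continuity give the first claim. The second is the first applied to the perturbed model. ∎

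### 3.2. The star–edge bound

The next lemma is the counting argument of [4, 7, 8], written for conditional entropies.

**Lemma 3.2.** *If $Y$ is the observation of a finite dynamics and $W$ is a finitely valued local factor on the half-edges, then*

$$
\limsup_N\frac1NH(Y,W\mid G_N)\le\mathcal F(Y,W).
$$

*Proof.* Put $L_e=(W_e,W_{e'})$, and let $V$ be a uniform vertex. By the chain rule and subadditivity,

$$
\begin{aligned}
H(Y,W\mid G)&=H(Y,L)+H(G\mid Y,L)-H(G)\\
&\le N\,H(Y_V,L_{\partial V}\mid d_V)+H(G\mid L)-H(G).
\end{aligned}
$$

By local convergence and uniform integrability of the degrees, $H(Y_V,L_{\partial V}\mid d_V)$ tends to the first term of (2.9).

Let $n=\sum_vd_v$, and let $n_l$ count the half-edges with label $l$. A half-edge labelled $(w,w')$ must be matched to one labelled $(w',w)$. By Stirling's formula, the number of such matchings has logarithm $\frac12\sum_l(n_l\ln n_l-n_l)+O(\ln N)$. Likewise $H(G)=\frac12(n\ln n-n)+O(\ln N)$. Hence

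$$
H(G\mid L)-H(G)\le\frac n2\,\mathbb E\sum_l\frac{n_l}n\ln\frac{n_l}n+O(\ln N).
$$

The frequencies $n_l/n$ converge in probability to the law of $(W_e,W_{e'})$, and $n/N\to c$. ∎

### 3.3. From a fixed point to a local labelling

Let $\pi=\mathsf T\pi$ and $0<s<1$. Then $\mathsf T_s\pi=\mathsf P_s\pi\succeq\pi$. By Lemma 3.1, the channels $\mathsf T_s^k\pi$ increase to a fixed point $\pi_s$ of $\mathsf T_s$, and

$$
\mathcal B_s(\pi_s)\le\mathcal B(\pi)+s\,\eta(\pi).\tag{3.2}
$$

The *visible part* of a branch consists of its degrees, its numbering and its observations $Y^s$. The *decorated branch* also includes all its states.

**Proposition 3.3.** *For every $\varepsilon>0$ and every neighbourhood of $\pi_s$, there is a finitely valued local factor $W$ with the following properties. The label $W_e$ is a function of the decorated branch behind $e$, the channel from $\xi_e$ to $W_e$ lies in the given neighbourhood, and*

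$$
\mathcal F(Y^s,W)\le h_2(s)+\mathcal B(\pi)+s\,\eta(\pi)+\varepsilon.
$$

We need the fact that a small amount of pinning compensates exactly for a fine enough quantisation. Write $Q\rho$ for the channel $\rho$ followed by a map $Q$.

**Lemma 3.4.** *For every channel $\rho$ and $0<s<1$, there is a measurable map $Q$ from $\Pr(A)$ to a finite set such that $\mathsf P_s(Q\rho)\succeq\rho$.*

This lemma is proved in the Appendix.

*Proof of Proposition 3.3.* Consider the branch behind $e$, with $\xi_e\sim p$. Its top vertex forms generation $1$. We say that $e$ has level $0$, and that the half-edges of generation $k$ pointing away from $e$ have level $k$. Let $\mathcal G_k$ be generated by the first $k$ decorated generations.

Suppose that we observe the visible part of these generations, together with independent outputs of a channel $\nu$ at level $k$. By the Markov property, this experiment is the channel $\mathsf T_s^k\nu$ for the input $\xi_e$. Its posterior is computed by the BP recursion, in which a pinned vertex returns the point mass at the true transcript.

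*Step 1: the messages are functions of the branch.* Take $\nu=\pi_s$. Since $\mathsf T_s\pi_s=\pi_s$, the joint laws of the first $k$ decorated generations and their messages are consistent in $k$. Kolmogorov's theorem gives messages on the whole branch that satisfy the recursion. Given $\mathcal G_k$, those at level $k$ are independent outputs of $\pi_s$. Let $m_e$ be the message at level $0$.

From each message at level $k$, simulate an output of $\pi\preceq\pi_s$. Let $g_k$ be the result of the recursion started from these outputs. By (2.4),

$$
\mathbb E|m_e-g_k|^2=\chi(\pi_s)-\chi(\mathsf T_s^k\pi)\to0.\tag{3.3}
$$

Select each half-edge of level $k$ independently with probability $s$, and redraw the outputs of $\pi$ at the selected ones. Let $g'_k$ be the new result of the recursion.

The observations behind $g_k$ and $g_k'$ can both be simulated from a single experiment. It reveals the visible part, the original outputs, the selected half-edges and their true transcripts. This experiment is $\mathsf T_s^k\mathsf P_s\pi=\mathsf T_s^{k+1}\pi$. Two applications of (2.4) give

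$$
\mathbb E|g_k-g_k'|^2\le4\big(\chi(\mathsf T_s^{k+1}\pi)-\chi(\mathsf T_s^k\pi)\big)\to0.
$$

Given $\mathcal G_k$, the vector $g_k$ is a function of finitely many independent outputs. Let $\sum_Jg_{k,J}$ be its Hoeffding decomposition, indexed by the subsets $J$ of level $k$. Then

$$
\begin{aligned}
\mathbb E\big[|g_k-g_k'|^2\mid\mathcal G_k\big]
&=2\sum_J\big(1-(1-s)^{|J|}\big)\,\mathbb E\big[|g_{k,J}|^2\mid\mathcal G_k\big]\\
&\ge2s\,\mathbb E\big[|g_k-\mathbb E[g_k\mid\mathcal G_k]|^2\mid\mathcal G_k\big].
\end{aligned}
$$

Together with (3.3), this shows that $\mathbb E[g_k\mid\mathcal G_k]\to m_e$ in $L^2$. Hence $m_e$ is a function of the decorated branch. Given its input, each sub-branch with its messages has the same law as the whole branch. So the same function gives the message at every level.

*Step 2: finitely many symbols determine the messages.* Let $\tilde m_e$ be the BP update at the top vertex, computed from its observation $Y$ and the messages of level $1$, without using its pinning. The corresponding channel is $\rho=\mathsf T\pi_s\succeq\pi$. Take $Q$ from Lemma 3.4 and define

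$$
\zeta_e=\begin{cases}\xi_e&\text{if the top vertex is pinned,}\\ Q(\tilde m_e)&\text{otherwise,}\end{cases}
$$

with disjoint alphabets for the two cases. The channel of $\zeta_e$ is $\nu=\mathsf P_s(Q\rho)$. It satisfies $\pi\preceq\nu\preceq\pi_s$, so $\mathsf T_s^k\nu\to\pi_s$.

Let $\mathcal O_k$ be generated by the visible part of the first $k$ generations and the messages of level $k$. The posterior of $\xi_e$ given $\mathcal O_k$ is $m_e$. All labels $\zeta$ of level at most $k$ are $\mathcal O_{k+1}$-measurable.

The visible part of the first $k$ generations and the labels $\zeta$ of level $k$ form the channel $\mathsf T_s^k\nu$. By (2.4), the corresponding posterior tends to $m_e$ in $L^2$. Therefore $m_e$ is measurable with respect to the $\sigma$-algebra $\mathcal W_e$ generated by the visible part of the whole branch and its labels $\zeta$ at all levels.

We now exhaust $\mathcal W_e$ by finite partitions. Put $W^0_e=\zeta_e$. Suppose that the top vertex $v$ has degree $d$ and that $e'$ is its $i$-th half-edge. For $k\ge1$ put

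$$
W_e^k=\begin{cases}\big(\zeta_e,d,i,Y_v^s,(W_f^{k-1})_{f\in\partial v\setminus\{e'\}}\big)&\text{if }d\le k,\\(\zeta_e,*)&\text{if }d>k.\end{cases}\tag{3.4}
$$

By induction, $W^k_e$ takes finitely many values and determines $W^{k-1}_e$. These variables generate $\mathcal W_e$, and $W_e^k$ is $\mathcal O_{k+1}$-measurable. The posterior of $\xi_e$ given $W^k_e$ is thus $\mathbb E[m_e\mid W_e^k]$, which converges to $m_e$. In particular, the channel $\rho_k$ of $W^k_e$ converges to $\pi_s$.

*Step 3: the star–edge entropy.* Define these labels on all half-edges of $\mathbb T$. By the Markov property, the labels $(W^k_e)_{e\in\partial o}$ are the outputs of the star experiment for $\rho_k$. The probability of given values of the observation and these outputs is $z_d$ times the product of the probabilities of the outputs under the input law $p$. Taking logarithms and using (2.3), and then adding the pinning, we get

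$$
H(Y_o^s,W^k_{\partial o}\mid d_o)=h_2(s)+\mathcal V(\rho_k)+s\,\eta(\rho_k)+c\,H(W_e^k).
$$

In the edge-rooted tree,

$$
H(W_e^k,W_{e'}^k)=2H(W_e^k)-\mathcal E(\rho_k,\rho_k).
$$

The entropies $H(W^k_e)$ cancel in (2.9), which leaves

$$
\mathcal F(Y^s,W^k)=h_2(s)+\mathcal B_s(\rho_k)+H\big((W^k_{e'})_{e\in\partial o}\mid d_o,Y_o^s,W^k_{\partial o}\big).
$$

For $e\in\partial o$, the branch behind $e'$ has top vertex $o$. By (3.4), the last term therefore equals

$$
H\big((\zeta_{e'})_{e\in\partial o}\mid d_o,Y_o^s,W^k_{\partial o}\big).
$$

The labels $\zeta_{e'}$ are functions of $d_o$, $Y_o^s$ and $(m_e)_{e\in\partial o}$. By Step 2 they are determined in the limit $k\to\infty$. Their alphabet does not depend on $k$, so their entropy given $d_o=d$ is $O(d)$. By martingale convergence and dominated convergence, the term tends to zero. Thus

$$
\mathcal F(Y^s,W^k)\to h_2(s)+\mathcal B_s(\pi_s).
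$$

Fix $k$ large. Approximate $W_e^k$ in probability by a function $W_e$ of finitely many decorated generations, with the same alphabet. This is a local factor, because the dynamics has finite range. Both its channel and $\mathcal F(Y^s,W)$ converge under this approximation, the latter by dominated convergence in $d$. Inequality (3.2) finishes the proof. ∎

Apply Lemma 3.2 to the perturbed model and subtract $H(S)=Nh_2(s)$. The labelling of Proposition 3.3 satisfies

$$
\limsup_N\frac1NH(Y^s,W\mid G_N,S)\le\mathcal B(\pi)+s\,\eta(\pi)+\varepsilon.\tag{3.5}
$$

The entropy on the left is at least $H(Y\mid G_N)$. Letting $\varepsilon$ and $s$ tend to zero gives the upper bound

$$
\limsup_N\frac1NH(Y\mid G_N)\le h.\tag{3.6}
$$

### 3.4. The cavity computation

In this subsection $D$ has bounded support and $t\in(0,1)$ is fixed. Constants may depend on both.

Take $n$ vertices with i.i.d. degrees of law $D$. Draw $M\sim\mathrm{Poiss}(tcn/2)$ and a uniform partial matching with $M$ edges, or as many as possible if there are too few half-edges. Let $U$ be the set of unmatched, or *free*, half-edges. To each of them attach an independent random branch. These branches take part in the dynamics, but nothing about them is observed, not even their shape. Finally, pin each of the $n$ vertices with probability $s=u/\sqrt n$, where $u$ is uniform on $[0,1]$.

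Let $\Gamma=\Gamma_n$ record the degrees, the matching, $u$ and the pinned set. Write $\mathbb E_\Gamma$ for expectation given $\Gamma$. The law of the states and observations given $\Gamma$ is (2.1), with an extra factor $\kappa(\xi_e)$ for each $e\in U$. Let $\mathcal Z=\mathbb P(Y^s\mid\Gamma)$, let $\langle\cdot\rangle$ be the posterior average, and put

$$
\Phi_n=-\mathbb E\ln\mathcal Z=H(Y\mid\Gamma_n)+O(\sqrt n).
$$

For a probability measure $\rho$ on $\Pr(A)$, write $\rho^t=t\rho+(1-t)\delta_p$.

**Proposition 3.5.** *There is $\rho\in\mathcal C$ with $\rho=\mathsf T\rho^t$ and*

$$
\liminf_n\frac{\Phi_n}n\ge\mathcal V(\rho^t)+\frac{tc}2\,\mathcal E(\rho,\rho).
$$

We start with some estimates. The ratio $|U|/n$ tends to $(1-t)c$ in probability. It is below half this value with exponentially small probability, and we disregard that event.

Call a tuple of free half-edges *good* if the balls of radius $\tau+1$ around their vertices are disjoint and contain no cycle. The expected number of cycles of any fixed length is bounded. So, for tuples of bounded length, the proportion that are not good is at most some $b(\Gamma)$ with $\mathbb E\,b(\Gamma)=O(1/n)$. A good half-edge has its transcript in $A$, since its neighbourhood occurs with positive probability in the tree. For $a\in A$ put

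$$
\hat p(a)=\frac1{|U|}\sum_{e\in U}\mathbf 1(\xi_e=\bar a).
$$

**Lemma 3.6.** *We have $\mathbb E|\hat p-p|^4=O(n^{-2})$. Moreover, $\operatorname{Var}_\Gamma(\ln\mathcal Z)=o(n^2)$ uniformly in $\Gamma$.*

This is proved in the Appendix. We also use the pinning argument of [21]. For a fixed graph and a set $B$ of vertices, differentiation in the pinning probability gives

$$
-\frac d{ds}H(\sigma_B\mid Y^s)=\frac1{1-s}\sum_vI(\sigma_B;\sigma_v\mid Y^s).
$$

Average this over $s\in[0,n^{-1/2}]$. For a uniform vertex $v$, the mean of $I(\sigma_B;\sigma_v\mid Y^s)$ is then $O(|B|/\sqrt n)$. By the chain rule and Pinsker's inequality, a bounded number of independent uniform $e_1,\dots,e_j\in U$ satisfy

$$
\mathbb E\Big|\Big\langle\prod_{i\le j}\mathbf 1(\xi_{e_i}=a_i)\Big\rangle-\prod_{i\le j}\big\langle\mathbf 1(\xi_{e_i}=a_i)\big\rangle\Big|\to0\quad\text{for all }a_1,\dots,a_j.\tag{3.7}
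$$

Define $\mu_e(a)=\langle\mathbf 1(\xi_e=\bar a)\rangle$ for good $e\in U$, and $\mu_e=p$ for the other free half-edges. Let

$$
\rho_n=\frac1{|U|}\sum_{e\in U}\delta_{\mu_e}.
$$

By Lemma 3.6, the mean of $\rho_n$ tends to $p$ in probability. We use (2.5) and (2.6) to extend $\mathsf T,\mathcal V,\mathcal E$ continuously to all probability measures on $\Pr(A)$.

*Proof of Proposition 3.5.* Consider two random operations on $\Gamma_n$.

- **(E)** Join two uniform free half-edges $e_1,e_2$.
- **(V)** Add an unpinned vertex of degree $d\sim D$. Select each of its half-edges with probability $t$, and call $J$ the selected set. Join each $i\in J$ to a uniform free half-edge $e_i$, and give new branches to the others.

In both cases the chosen free half-edges are distinct and lose their branches. Each operation affects a bounded number of observations, so it changes the entropy by $O(1)$.

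*Step 1: the entropy increments.* For a good tuple, all transcripts on the new edges and at the new vertex lie in $A$. By (2.1) and (2.2), the new joint law is then the old one multiplied by

$$
K=\frac{\mathbf 1(\xi_{e_1}=\bar\xi_{e_2}\in A)}{p(\xi_{e_1})}\ \text{ for (E)},\qquad
K(\mathbf a,x,y)=P_d(\mathbf a,x,y)\prod_{i\in J}\frac{\mathbf 1(\xi_{e_i}=\bar a_i)}{p(a_i)}\ \text{ for (V)}.
$$

For (V), put $K(y)=\sum_{\mathbf a,x}K(\mathbf a,x,y)$ and $K=\sum_yK(y)$. For (E), let $y$ take a single value and put $K(y)=K$. These factors are bounded. The new evidence is $\mathcal Z\langle K(y)\rangle$. Also $\mathbb E_\Gamma K=1$, because the new law is a probability measure. The entropy therefore changes by

$$
-\mathbb E_\Gamma\sum_y\Lambda(\langle K(y)\rangle)-\mathbb E_\Gamma\big[(K-1)(\ln\mathcal Z-\mathbb E_\Gamma\ln\mathcal Z)\big].\tag{3.8}
$$

By Lemma 3.6, the expression (3.8) is $o(n)$ uniformly over all tuples, good or not. We may thus average it over independent uniform $e_i\in U$, at a cost of $o(n)\,\mathbb E\,b(\Gamma)=o(1)$.

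Let $\bar K$ be the average of $K$ over the choices made in the operation, and put $\theta=\hat p-p$. For (E),

$$
\bar K=\sum_{a\in A}\frac{\hat p(a)\hat p(\bar a)}{p(a)}=1+2\sum_{a\in A}\theta(a)+O(|\theta|^2).
$$

For (V), using (2.3),

$$
\bar K=\sum_dD(d)\sum_{\mathbf a,x,y}P_d(\mathbf a,x,y)\prod_{i\le d}\Big(1+t\,\frac{\theta(a_i)}{p(a_i)}\Big)=1+tc\sum_{a\in A}\theta(a)+O(|\theta|^2).
$$

Good half-edges have transcripts in $A$, so $|\sum_a\theta(a)|\le b(\Gamma)$. By Lemma 3.6 and the Cauchy–Schwarz inequality, the mean of the second term of (3.8) is $O(1/n)\cdot o(n)=o(1)$.

In the first term we factorise the posterior by (3.7). The mean increments of the two operations are therefore

$$
\Delta_{\rm E}=-\mathbb E\,\mathcal E(\rho_n,\rho_n)+o(1),\qquad\Delta_{\rm V}=\mathbb E\,\mathcal V(\rho_n^t)+o(1).\tag{3.9}
$$

*Step 2: adding one vertex.* Write the Poisson number of edges of $\Gamma_{n+1}$ as $M+M'$, with an independent $M'\sim\mathrm{Poiss}(tc/2)$. Up to $o(1)$ in total variation, the last vertex is unpinned and has no loop, and its degree and set $J$ of matched half-edges are distributed as in (V), independently of the other degrees, of $M$ and of $M'$. Removing it leaves a uniform matching with $M+M'-|J|$ edges. The change in the pinning probability affects $O(n^{-1/2})$ vertices on average.

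Thus $\Gamma_{n+1}$ is obtained from $\Gamma_n$ by adding or removing uniform edges, with net change $M'-|J|$, and then applying (V) with this $J$. Even on the exceptional event the two matchings can be coupled to differ in $O(1+M')$ edges, so that event contributes $o(1)$ to the entropy difference.

Shifting $M$ by a fixed integer changes its law by $o(1)$ in total variation. So, given $(d,J,M')$, each intermediate graph has asymptotically the law of $\Gamma_n$, and (3.9) applies to every step. Since $\mathbb E[M'-|J|]=-tc/2$, we get

$$
\Phi_{n+1}-\Phi_n=\mathbb E\Big[\mathcal V(\rho_n^t)+\frac{tc}2\,\mathcal E(\rho_n,\rho_n)\Big]+o(1).\tag{3.10}
$$

The same reasoning shows that $\Gamma_{n+1}$ is within $o(1)$ in total variation of the result of applying (V) to $\Gamma_n$.

*Step 3: the fixed point equation.* After (V), the new observation $y$ has weight $\langle K(y)\rangle$. The posterior of the old variables becomes $\langle\,\cdot\,K(y)\rangle/\langle K(y)\rangle$. For a uniform $e\in U$, the mean change of $\mu_e(a)$ in absolute value is therefore

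$$
\mathbb E\sum_y\big|\langle\mathbf 1(\xi_e=\bar a)K(y)\rangle-\mu_e(a)\langle K(y)\rangle\big|+o(1),
$$

which tends to zero by (3.7). Inside a continuous function $g$ we may thus replace $\rho_{n+1}$ by the measure $\rho_n$ computed from the old data. Since $\bar K\to1$ in $L^1$,

$$
\mathbb E\,g(\rho_{n+1})=\mathbb E\,g(\rho_n)+o(1).\tag{3.11}
$$

Let $\phi$ be continuous on $\Pr(A)$. By exchangeability of the vertices,

$$
\mathbb E\Big[g(\rho_{n+1})\int\phi\,d\rho_{n+1}\Big]=\frac1{(1-t)c}\,\mathbb E\Big[g(\rho_{n+1})\sum_{e\in\partial(n+1)\text{ free}}\phi(\mu_e)\Big]+o(1).
$$

At a free half-edge of the new vertex, $\mu_e$ is a marginal of $\langle K(\cdot,\cdot,y)\rangle$, divided by $\langle K(y)\rangle$. Hence $\langle K(y)\rangle\phi(\mu_e)$ is a continuous function of $\langle K(\cdot,\cdot,y)\rangle$, and we may factorise the posterior by (3.7). This produces the integrand of (2.5), with $m_j=\mu_{e_j}$ for $j\in J$ and $m_j=p$ otherwise. The right side is therefore $\mathbb E[g(\rho_n)\int\phi\,d\mathsf T\rho_n^t]+o(1)$.

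Applying (3.11) to the left side, we conclude that

$$
\mathbb E\Big[g(\rho_n)\Big(\int\phi\,d\rho_n-\int\phi\,d\mathsf T\rho_n^t\Big)\Big]\to0
$$

for all continuous $g$ and $\phi$. Every limit in law $\rho$ of $\rho_n$ thus satisfies $\rho\in\mathcal C$ and $\rho=\mathsf T\rho^t$ almost surely.

Finally, $\liminf\Phi_n/n\ge\liminf(\Phi_{n+1}-\Phi_n)$. Take a subsequence that attains the latter limit and along which $\rho_n$ converges in law. In (3.10), some realisation of the limit gives a value no larger than the mean. ∎

### 3.5. Passing to the limit

Return to a general $D$. Let $D_\Delta$ be $D$ conditioned on $d\le\Delta$, and take $t=1-1/\Delta$. We compare the corresponding graph $\Gamma_N$ with $G_N$. In this subsection, *few* means $o(N)$ in expectation, when $N\to\infty$ and then $\Delta\to\infty$.

After relabelling, the two degree sequences agree outside few vertices, which carry few half-edges. Uniform matchings of two sets that differ in $k$ elements can be coupled to differ in $O(k)$ edges. The partial matching is obtained by deleting few further edges. So the two graphs differ only at a set $B$ of few vertices.

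For any $L$, the number of vertices within distance $\tau$ of $B$ in $G_N$ is at most

$$
L|B|+\#\{v:\text{the ball of radius }2\tau\text{ around }v\text{ has more than }L\text{ vertices}\}.
$$

By local convergence these vertices are few, and by uniform integrability they carry few half-edges. With the same $\omega$ in both graphs, all other observations agree. The entropies of $Y$ on the two graphs therefore differ by $o(N)$ in the same double limit.

Let $\rho_{(\Delta)}$ be given by Proposition 3.5, and let $\pi$ be a limit point as $\Delta\to\infty$. The function $\kappa$ associated with $D_\Delta$ converges to the one associated with $D$. The support of the associated law $p$ is contained in $A$, and hence equals $A$ for large $\Delta$. So each term of (2.5) and (2.6) converges, and the tails in $d$ are uniformly small. It follows that $\pi\in\mathcal C$, that $\pi=\mathsf T\pi$, and that

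$$
\liminf_N\frac1NH(Y\mid G_N)\ge\mathcal B(\pi)\ge h.
$$

With (3.6), this proves the limit in Theorem 2.1.

For convergence in probability, modify the dynamics so that vertices of degree above $\Delta$ send and output constants. As above, this changes the entropy on the realised graph by $o(N)$ in $L^1$, in the double limit. In the modified dynamics, switching two edges affects at most $C(\Delta)$ observations, so it changes the entropy by at most $C'(\Delta)$. The Azuma–Hoeffding inequality for the martingale that exposes the matching gives concentration. This completes the proof of Theorem 2.1. ∎

## 4. The posterior distribution: proof of Theorem 2.2

Give the vertices independent uniform marks in $[0,1]$, and pin $v$ at density $s$ when its mark is at most $s$. Unless stated otherwise, entropies are conditional on $G_N$ and on all the marks. This extra conditioning does not change the posterior. We write $o(1)$ for a quantity that vanishes when $N\to\infty$ and then $s\downarrow0$.

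We use Pinsker's inequality in the following form. For $\sigma$-algebras $\mathcal A\subseteq\mathcal A'$ and a discrete variable $\sigma$,

$$
2\,\mathbb E\,\|\mathbb P(\sigma\in\cdot\mid\mathcal A')-\mathbb P(\sigma\in\cdot\mid\mathcal A)\|_{\rm TV}^2\le H(\sigma\mid\mathcal A)-H(\sigma\mid\mathcal A').\tag{4.1}
$$

### 4.1. The slope of the entropy

Put

$$
h_N(s)=\frac1NH(Y^s),\qquad\eta_N(s)=\frac1N\sum_vH(\sigma_v\mid Y^s),\qquad\eta^*=\eta(\pi^*).
$$

Then

$$
h_N'(s)=\frac1N\sum_vH(\sigma_v\mid Y,\sigma_{S\setminus\{v\}})=\frac{\eta_N(s)}{1-s}.
$$

The middle expression is bounded and nonincreasing in $s$, so $h_N$ is concave and uniformly Lipschitz. By Theorem 2.1 and (2.8), $h_N(s)$ converges to $h(s)=\mathcal B_s(\nu_s)$ for some fixed point $\nu_s$ of $\mathsf T_s$.

Since $\mathsf T\nu_s\preceq\nu_s$, Lemma 3.1 gives $\mathcal B(\nu_s)\ge h$. Hence $h(s)\ge h+s\,\eta(\nu_s)$. As $s\downarrow0$ we have $h(s)\to h$, so every limit point of $\nu_s$ is a minimiser in Theorem 2.1. By the choice of $\pi^*$, it follows that $\liminf_{s\downarrow0}\eta(\nu_s)\ge\eta^*$.

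On the other hand, (3.5) with $\pi=\pi^*$ gives $h(s)\le h+s\eta^*$. Therefore

$$
h(s)=h+s\eta^*+o(s).\tag{4.2}
$$

Concavity gives $h_N'(s)\ge(h_N(2s)-h_N(s))/s$, and so

$$
\eta_N(s)\ge\eta^*-o(1).\tag{4.3}
$$

### 4.2. The marginals

Apply Proposition 3.3 with $\pi=\pi^*$, pinning density $r=s/2$ and $\varepsilon=s^2$. Let $\rho_W$ be the channel of the resulting labelling $W$. Choose it so close to $\pi^*_r$ that

$$
\eta(\rho_W)-\eta(\pi^*_r)\to0,\qquad\mathcal L(\rho_W)-\mathcal L(\pi_r^*)\to0\ \text{ weakly,}
$$

as $s\downarrow0$. Subtracting (4.2) from (3.5) shows that the data nearly determine the labels:

$$
\limsup_N\frac1NH(W\mid Y^r)\le h+r\eta^*+s^2-h(r)=o(s).
$$

The labelling $W$ depends on the marks only through the set pinned at density $r$. Hence, for $u>r$,

$$
-\frac d{du}H(W\mid Y^u)=\frac1{1-u}\sum_vI(W;\sigma_v\mid Y^u).
$$

Integrating over $[r,s]$, we find $u=u_N$ in this interval such that

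$$
\frac1N\sum_vI(W;\sigma_v\mid Y^u)=o(1).\tag{4.4}
$$

Let $V$ be a uniform vertex. Let $\mathcal A_1$ be generated by $(d_V,Y_V,W_{\partial V})$ alone. Let $\mathcal A_2,\mathcal A_3,\mathcal A_4$ be generated by $V$, the graph and the marks, together with $(Y^u,W)$, $Y^u$ and $Y^s$ respectively. Thus

$$
\mathcal A_1\subseteq\mathcal A_2\supseteq\mathcal A_3\subseteq\mathcal A_4.
$$

Let $H_j$ be the entropy of $\sigma_V$ given $\mathcal A_j$ only. By local convergence, $H_1\to\eta(\rho_W)$ as $N\to\infty$. Also $\eta(\pi_r^*)\le\eta^*$, because $\pi^*_r\succeq\pi^*$. With (4.4) and (4.3), we obtain

$$
\eta^*\ge\eta(\pi_r^*)\ge H_1-o(1)\ge H_2-o(1)\ge H_3-o(1)\ge H_4-o(1)\ge\eta^*-o(1).\tag{4.5}
$$

All these entropies thus agree up to $o(1)$. By (4.1), so do the four posteriors of $\sigma_V$, in mean total variation.

As $N\to\infty$, the posterior given $\mathcal A_1$ approaches the posterior of the star experiment for $\rho_W$, evaluated at $(d_V,Y_V,W_{\partial V})$. This is a local function. The empirical law over the vertices of its $X$-marginal therefore converges in probability to $\mathcal L(\rho_W)$.

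Finally, $\pi^*_r\succeq\pi^*$, and $\eta(\pi_r^*)\to\eta^*$ by (4.5). Applying (4.1) in the star experiment gives $\mathcal L(\pi_r^*)\to\mathcal L(\pi^*)$. This proves the first assertion of Theorem 2.2.

### 4.3. Decoupling and concentration of multioverlaps

By (4.5), $\eta_N(s)=\eta^*+o(1)$. A uniform vertex outside the set pinned at density $s$ can be chosen inside the set pinned at density $2s$, unless the two sets coincide. That event has exponentially small probability. Consequently

$$
\frac1{N^2}\sum_{v,w}I(\sigma_v;\sigma_w\mid Y^s)\le\eta_N(s)-\eta_N(2s)+o(1)=o(1).\tag{4.6}
$$

Pinsker's inequality gives the second assertion.

For the third, $\langle R\rangle_s=N^{-1}\sum_v\prod_j\mu_v^s(f_j)$ converges to the stated value by the first assertion. Moreover,

$$
\langle R^2\rangle_s-\langle R\rangle_s^2=\frac1{N^2}\sum_{v,w}\Big(\prod_{j\le k}\mu^s_{vw}(f_j\otimes f_j)-\prod_{j\le k}\mu_v^s(f_j)\,\mu_w^s(f_j)\Big).
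$$

The mean of this expression tends to zero by the second assertion. ∎

## 5. The case of general factors: proof of Theorem 2.5

Suppose first that $Y$ comes from a finite dynamics. Any finitely valued factor $W$ can be approximated in probability by local ones, and $\mathcal F(Y,W)$ converges under this approximation. Lemma 3.2 and Theorem 2.1 therefore give $h\le\inf_W\mathcal F(Y,W)$.

Conversely, Proposition 3.3 with $\pi=\pi^*$ provides $W$ such that

$$
\mathcal F(Y,W)\le\mathcal F(Y^s,W)\le h+h_2(s)+s\eta^*+\varepsilon.
$$

Letting $s$ and $\varepsilon$ tend to zero proves the theorem for finite dynamics.

Now consider a finitely valued local factor. It can be approximated in probability by one that reads only finitely many binary digits of each $\omega_v$, and that is constant when its ball contains a degree above some cutoff. A finite dynamics computes such a factor: the vertices forward what they have learned, or a flag signalling a large degree. So in the definition of modelling we may take $Y'$ to come from a finite dynamics.

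Let $\mathcal Y$ be the alphabet, let $\varepsilon<1/2$, and put $\delta=h_2(\varepsilon)+\varepsilon\ln|\mathcal Y|$. Fano's inequality gives

$$
\limsup_N\frac1N\big|H(Y^N\mid G_N)-H(Y'\mid G_N)\big|\le\delta,\qquad\sup_W\big|\mathcal F(Y,W)-\mathcal F(Y',W)\big|\le\delta.
$$

Letting $\varepsilon\downarrow0$ finishes the proof. ∎

## 6. Proof of the corollaries: optimal errors and sensors

*Proof of Corollary 2.3.* The function $\phi(\mu)=\inf_{\hat x}\sum_x\mu(x)\ell(x,\hat x)$ is Lipschitz, and $\mathcal R_N(s)=N^{-1}\sum_v\mathbb E\,\phi(\mu^s_v)$. Theorem 2.2 gives the first claim. The lower bound follows from $\mathcal R_N(0)\ge\mathcal R_N(s)$.

For the upper bound, run $k$ iterations of BP from the messages $p$, and take the best decision for the resulting marginal. By local convergence, the error tends to $\mathcal R(\mathsf T^k\delta_p)$. This tends to $\mathcal R(\pi^{\rm BP})$ as $k\to\infty$. If $\pi^{\rm BP}$ is the only minimiser, the two bounds coincide. ∎

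*Proof of Corollary 2.4.* Let $h_N(\alpha,s)$ be the entropy per vertex of the data, given the graph and the positions of the sensors and of the pinned vertices. Let $x_N(\alpha,s)$ be the average over $v$ of the conditional entropy of $X_v$ given the data. As in Section 4.1, $h_N$ is concave in $\alpha$, with derivative $x_N(\alpha,s)/(1-\alpha)$. Also $|h_N(\alpha,s)-h_N(\alpha,0)|\le Cs$.

By Theorem 2.1, $h_N(\cdot,0)$ converges to a concave function. Let $\alpha$ be a point where this limit is differentiable. Bounding derivatives by difference quotients shows that $x_N(\alpha',s)$ has a single limit when $N\to\infty$ and then $(\alpha',s)\to(\alpha,0)$. This includes the cases $\alpha'=\alpha$ and $s=0$.

Compare $(\alpha,s)$ with $(\alpha,0)$. By (4.1), pinning changes the marginals of the $X_v$ by $o(1)$ on average. The first assertion of Theorem 2.2, and the limit of the errors, therefore hold at $s=0$.

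Next compare $(\alpha',0)$ with $(\alpha,0)$, for $\alpha'\downarrow\alpha$. The argument for (4.6), with one extra sensor in place of one extra pinned vertex, gives the second assertion at $s=0$. The third follows from the first two as before. ∎

## Appendix

### Proof of Lemma 3.4

Choose $\delta>0$ with $(1-s)(1+\delta)^2\le1$. Partition $\Pr(A)$ into countably many Borel cells such that any two points $m,m'$ of a cell satisfy $m\le(1+\delta)m'$ coordinatewise. All points of a cell then have the same support.

For each support $F\subseteq A$ that has positive $\rho$-mass, choose a cell $C_F$ with this support and with $\rho(C_F)>0$. Keep finitely many cells of support $F$, including $C_F$, so that the union $R_F$ of the others satisfies

$$
\rho_a(R_F)\le\delta\,\rho_a(C_F)\qquad\text{for all }a\in A.
$$

This is possible because the right side is positive for $a\in F$, and both sides vanish for $a\notin F$. Let $Q$ map each kept cell to its name, and $R_F$ to the name of $C_F$. On the remaining null set, $Q$ is constant.

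Given the name of a cell $C$, draw a point from $\rho(\cdot\mid C)$. Call $\rho'_a$ the law of this point when the input is $a$. For $m\in C$,

$$
\frac{d\rho_a'}{d\rho}(m)\le(1+\delta)\frac{\rho_a(C)}{\rho(C)}\le(1+\delta)^2\frac{m(a)}{p(a)}.
$$

Hence $(1-s)\rho_a'\le\rho_a$.

To simulate $\rho$ from $\mathsf P_s(Q\rho)$, use this draw when the input is not revealed. When the input $a$ is revealed, draw from the probability measure $(\rho_a-(1-s)\rho'_a)/s$. The output has law $\rho_a$. ∎

### Proof of Lemma 3.6

Fix $a\in A$ and let $\Sigma=\sum_{e\in U}(\mathbf 1(\xi_e=\bar a)-p(a))$. Explore the neighbourhood of a given vertex, including the attached branches. Behind each half-edge, matched or free, one finds a size-biased degree. The exploration can thus be coupled, with error $O(n^{-1/2})$, to $\mathbb T$ with each half-edge of the root independently declared free with probability $1-t$. By (2.3), $\mathbb E\Sigma=O(\sqrt n)$.

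Now expose $M$, then the degrees one at a time, then the edges, and then the variables $\omega_v$ and the attached branches. By the bounded range of the dynamics and the coupling of matchings used in Section 3.5, each step after the first changes the conditional mean of $\Sigma$ by $O(1)$. For the same reason, $\mathbb E[\Sigma\mid M]$ is Lipschitz in $M$. The Azuma–Hoeffding inequality and the Poisson moments give $\mathbb E\Sigma^4=O(n^2)$. This proves the first claim.

The second claim is a blowing-up argument in the style of [20]. Fix $\Gamma$. The vector $Y^s$ has $n$ coordinates in an alphabet of bounded size $q$. It is a function of $O(n)$ independent variables, each of which affects $O(1)$ coordinates.

Put $L=-\ln\mathcal Z$, and let $L_0$ be the least number with $\mathbb P(L\le L_0)\ge n^{-1/4}$. The set $B$ of data with $L\le L_0$ has at most $\exp L_0$ elements. Let $f$ be the Hamming distance from $Y^s$ to $B$. By the Efron–Stein inequality, $\operatorname{Var}f\le Cn$. Since $f=0$ with probability at least $n^{-1/4}$, we get $\mathbb Ef^2\le Cn^{5/4}$. Hence $\mathbb P(f>n^{3/4})\le Cn^{-1/4}$.

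At most $\exp(L_0+Cn^{3/4}\ln n)$ data vectors lie within distance $n^{3/4}$ of $B$. Therefore

$$
\mathbb P(L>L_0+n^{4/5})\le Cn^{-1/4}+\exp\big(Cn^{3/4}\ln n-n^{4/5}\big),\qquad\mathbb P(L<L_0)\le n^{-1/4}.
$$

So $(L-L_0)/n\to0$ in probability, uniformly in $\Gamma$.

Finally, $L\ge0$ and $\mathbb P(L>n\ln q+x)\le\exp(-x)$. It follows that $L_0=O(n)$ and that $(L/n)^2$ is uniformly integrable. Hence $\operatorname{Var}_\Gamma L=o(n^2)$ uniformly in $\Gamma$. ∎
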